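\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{question}{Question}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
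\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Threefolds with torsion canonical bundle]{On the integral Hodge conjecture for threefolds with torsion canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I>1$ be the order of the canonical bundle of some smooth complex projective threefold. We prove that the integral Hodge conjecture holds for all threefolds whose canonical bundle has order $I$ if and only if $I$ is not a prime power. The counterexamples are K3 bundles over elliptic curves. For a very general base we identify the defect of the conjecture with the monodromy invariant part of the Brauer group of the fibre. We deduce that the primes at which the conjecture fails for threefolds of Kodaira dimension zero are exactly those up to $19$.
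\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a smooth complex projective threefold $X$, let $Z^4(X)$ be the group of integral Hodge classes in $H^4(X,\Z)$ modulo the classes of algebraic $1$-cycles. This group is finite, and it vanishes exactly when $X$ satisfies the integral Hodge conjecture. We call it the \emph{defect} of $X$. Koll\'ar \cite{Ko} found hypersurfaces of large degree with nonzero defect, whereas Voisin \cite{Vo06} proved that uniruled threefolds have none. The intermediate case of Kodaira dimension zero was raised by Totaro in \cite[\S 3]{To13}, and it is the subject of this paper.

The basic invariant of a threefold of Kodaira dimension zero is its \emph{index} $I(X)$, the least $m>0$ such that $H^0(X,mK_X)\neq 0$. When $K_X$ is torsion, $I(X)$ is its order in $\Pic(X)$. The forty orders that occur are known by \cite{Be83,MO}, and they are listed in Table \ref{table:main}.

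The conjecture holds in index $1$. This is due to Voisin \cite{Vo06} for Calabi--Yau threefolds, to Grabowski \cite{Gr} for abelian threefolds, and to Totaro \cite{To21} in general. It fails in index $2$: Benoist and Ottem \cite{BO} showed this for the product of an Enriques surface and a very general elliptic curve, and further examples were given by Diaz \cite{Di} and Alexandrou \cite{Al}. Colliot-Th\'el\`ene \cite{CT} extended the method of \cite{BO} to products with other surfaces. However, a product of a surface and a curve can only have index $1$, $2$, $3$, $4$ or $6$. These results leave open the following problem.

\begin{question}
For which orders of the canonical bundle does the integral Hodge conjecture hold? At which primes can it fail in Kodaira dimension zero?
\end{question}

To our knowledge, the conjecture had not been established for any index greater than $1$, and no prime $p\geq 5$ was known to divide the order of the defect in Kodaira dimension zero. Our first result answers the first half of the question.

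\begin{introthm}\label{thm:A}
Let $I>1$ be the order of the canonical bundle of some smooth complex projective threefold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $I$ is not a prime power, then every smooth complex projective threefold whose canonical bundle has order $I$ satisfies the integral Hodge conjecture.
\item If $I$ is a power of a prime $p$, then there is a smooth projective threefold $X$, defined over a number field, such that $K_X$ has order $I$ and $Z^4(X)$ is a nonzero $p$-group.
\end{enumerate}
\end{introthm}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\centering
\begin{tabular}{p{6.1cm}ll}
\hline
Order $I$ of $K_X$ & The conjecture & $Z^4(X)$\\
\hline
$1$ & holds \cite{To21} & $0$\\
$2$, $4$, $8$, $16$, $32$ & can fail & a $2$-group\\
$3$, $9$, $27$ & can fail & a $3$-group\\
$5$, $25$ & can fail & a $5$-group\\
$7$ & can fail & $(\Z/7\Z)^r$, $r\leq 3$\\
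$11$ & can fail & $(\Z/11\Z)^r$, $r\leq 2$\\
$13$, $17$, $19$ & can fail & $0$ or $\Z/I\Z$\\
$6$, $10$, $12$, $14$, $15$, $18$, $20$, $21$, $22$, $24$, $26$, $28$, $30$, $33$, $34$, $36$, $38$, $40$, $42$, $44$, $48$, $50$, $54$, $66$ & holds & $0$\\
\hline
\end{tabular}
\medskip
\caption{The integral Hodge conjecture for smooth projective threefolds with torsion canonical bundle.}\label{table:main}
\end{table}

Part (a) is proved one prime at a time. A threefold as in the statement carries an action of an abelian variety, whose finite subgroups act trivially on cohomology. For each prime $p$ dividing $I$ we find such a subgroup which has order prime to $p$ and a uniruled quotient. Voisin's theorem for the quotient then gives the conjecture at $p$ for the original threefold.

For part (b) we use the threefolds by which Beauville \cite{Be83} realized large indices. They are fibre bundles over an elliptic curve, and their defect is governed by the Brauer group of the fibre.

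\begin{introthm}\label{thm:B}
Let $S$ be a smooth complex projective surface with $H_1(S,\Z)=0$. Let $\sigma$ be an automorphism of $S$ of order $n\geq 2$ which has a fixed point and leaves no nonzero holomorphic $2$-form invariant. Let $\epsilon$ be a point of order $n$ on an elliptic curve $E$, and set
\[
X:=(S\times E)/\langle \sigma\times t_\epsilon\rangle .
\]
Then there is a natural surjection
\[
\Br(S)^\sigma\longrightarrow Z^4(X).
\]
It is an isomorphism if $j(E)$ is transcendental over a countable field of definition of $(S,\sigma)$.
\end{introthm}

To prove injectivity we let $E$ degenerate to a polygon of rational curves which is rotated by $t_\epsilon$. Every irreducible curve on the limit of $X$ then lifts to $S\times\PP^1$, so the transcendental classes of $S$ remain out of reach of algebraic cycles, although they have become Hodge classes on $X$. Bounding the curves on a singular limit is Koll\'ar's method \cite{Ko}. Degenerations of an elliptic factor were used by Gabber \cite{Ga} and in \cite{BO,CT}. In order to obtain examples over number fields we degenerate to positive characteristic, following an idea of Hassett and Tschinkel (see \cite{To13,BO}).

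Together with known results on minimal models, these theorems answer the second half of the question.

\begin{introthm}\label{thm:C}
Let $X$ range over the smooth complex projective threefolds of Kodaira dimension zero.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A prime $p$ divides the order of $Z^4(X)$ for some $X$ if and only if $p\leq 19$.
\item If a prime $p\geq 7$ divides the order of $Z^4(X)$, then $I(X)=p$ and $Z^4(X)\simeq(\Z/p\Z)^r$ with $1\leq r\leq 21/(p-1)$. All of these groups occur.
\item If $I(X)$ is not a prime power and is different from $6$, $10$ and $12$, then $Z^4(X)=0$.
\end{enumerate}
\end{introthm}

We do not know whether the three exceptions in (c) are needed. By Theorem \ref{thm:A}, they only concern threefolds without a smooth minimal model.

The plan of the paper is the following. In Section \ref{sec:background} we collect what we need about the defect, the index, the structure of threefolds with torsion canonical bundle, and Brauer groups of surfaces. Theorem \ref{thm:A}(a) is proved in Section \ref{sec:positive}, and Theorem \ref{thm:B} in Section \ref{sec:defect}. In Section \ref{sec:negative} we specialize to K3 surfaces, give examples, and prove Theorem \ref{thm:A}(b). Section \ref{sec:kod} contains the proof of Theorem \ref{thm:C}.

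\begin{notation}
Varieties are complex unless another base is specified. We write $q(X)=h^1(X,\sO_X)$, and $\Aut^0(X)$ for the identity component of the automorphism group of $X$. Translation by a point $x$ of an abelian variety is denoted by $t_x$. If a group $G$ acts on an abelian group $M$, then $M^G$ and $M_G$ are the invariants and the coinvariants; for $G=\langle\sigma\rangle$ we write $M^\sigma$ and $M_\sigma$. The $m$-th cyclotomic polynomial is $\Phi_m$, and $\varphi(m)$ is its degree. Poincar\'e duality is used to identify $H_2$ with $H^2$ on a surface, and with $H^4$ on a threefold.
\end{notation}

\section{Background and preliminary results}\label{sec:background}

\subsection{The defect}
The group $Z^4(X)$ is a birational invariant of smooth projective threefolds \cite[Lemma 15]{Vo07}. We rely on the following two vanishing results.

\begin{thm}[{\cite[Theorem 2]{Vo06}, \cite[Theorem 4.1]{To21}}]\label{thm:VT}
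Let $X$ be a smooth projective threefold. Then $Z^4(X)=0$ if $X$ is uniruled, and also if $X$ has Kodaira dimension zero and $H^0(X,K_X)\neq 0$.
\end{thm}

The next lemma lets us carry these statements along covers, in both directions.

\begin{lemma}\label{lem:transfer}
Let $X$ be a smooth projective threefold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A dominant rational map $X'\dashrightarrow X$ of degree $d$ from a smooth projective threefold induces a homomorphism $Z^4(X')\to Z^4(X)$ whose cokernel is killed by $d$.
\item Let $H\subset\Aut^0(X)$ be a finite subgroup and $Y\to X/H$ a resolution of singularities. If $Z^4(Y)=0$, then $Z^4(X)$ is killed by $|H|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), birational invariance allows us to assume that the map is a morphism $f$, and then $f_*f^*=d$.

For (ii), let $\Gamma\subset X\times Y$ be the closure of the graph of $X\dashrightarrow Y$. Choose a dense open subset $V$ of $X/H$ over which the resolution is an isomorphism and the quotient map is \'etale, and let $U\subset X$ be its preimage. The restrictions of $\Gamma$ to $U\times Y$ and to $X\times V$ both coincide with the graph of $U\to V$. Hence ${}^t\Gamma\circ\Gamma$ restricts on $U\times X$ to the sum of the graphs $\Gamma_h$ of the elements $h\in H$. By the localization sequence,
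\begin{equation}\label{eq:corr}
{}^t\Gamma\circ\Gamma=\sum_{h\in H}\Gamma_h+\sum_j a_jW_j\quad\text{in }\CH^3(X\times X),
\end{equation}
where the $a_j$ are integers and each $W_j$ is a subvariety which does not dominate the first factor.

On a suitable resolution of $W_j$, the first projection factors through a smooth projective variety $D_j$ of dimension at most $2$. Every class in $H^4(D_j,\Z)$ is algebraic, so $W_j$ sends all of $H^4(X,\Z)$ to algebraic classes. Now let $u\in H^4(X,\Z)$ be a Hodge class. Then $\Gamma_*u$ is a Hodge class on $Y$, hence it is algebraic, and so is $({}^t\Gamma\circ\Gamma)_*u$. Finally $h_*u=u$ for all $h\in H$, since $H$ lies in a connected group acting on $X$. Thus \eqref{eq:corr} shows that $|H|\cdot u$ is algebraic.
\end{proof}

\subsection{The index}
Let $X$ be a smooth projective threefold of Kodaira dimension zero. By the minimal model program and abundance \cite{Mori,Ka92}, $X$ is birational to a projective threefold $V$ with terminal singularities whose canonical class is torsion. The order of $K_V$ is $I(X)$.

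\begin{thm}[Beauville, Kawamata, Morrison]\label{thm:index}
With this notation, suppose that $I(X)>1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $q(X)=0$, then $I(X)\in\{2,3,4,5,6,8,10,12\}$.
\item If $q(X)>0$, then $V$ is smooth.
\item If $V$ is smooth, then $\varphi(I(X))\leq 20$.
\end{enumerate}
\end{thm}

\begin{proof}
In case (i) we have $\chi(\sO_V)\geq 1$, and the possible indices are determined in \cite{Ka86,Morrison}; see also \cite{Og}. For (ii), the Albanese map of $V$ is an \'etale locally trivial fibre bundle \cite[Theorem 8.3]{Ka85}, while terminal threefold singularities are isolated. For (iii) see \cite{Be83} and \cite[Corollary 5]{MO}.
\end{proof}

\begin{lemma}\label{lem:kill}
The group $Z^4(X)$ is killed by $I(X)$.
\end{lemma}

\begin{proof}
The index one cover of $V$ has degree $I(X)$, terminal singularities and trivial canonical class. Its resolutions have no defect by Theorem \ref{thm:VT}, and Lemma \ref{lem:transfer}(i) applies.
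\end{proof}

\subsection{Threefolds with torsion canonical bundle}
The following description goes back to Calabi and Matsushima \cite{Ma}. We include the short argument.

\begin{prop}\label{prop:structure}
Let $X$ be a smooth projective threefold whose canonical bundle has finite order $I>1$. Then $A:=\Aut^0(X)$ is an abelian variety of dimension $1$ or $2$, and
\[
X\simeq (F\times A)/G .
\]
Here $F$ is a connected smooth projective variety with $IK_F\sim0$, and $G$ is a finite subgroup of $A$, which acts on $F$ by automorphisms and on $A$ by translations. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the action of $G\subset\Aut^0(X)$ on $X$ is induced by its action on the factor $F$;
\item $H^0(F,\Omega^1_F)^G=0$;
\item for $m>0$, we have $H^0(F,mK_F)^G\neq 0$ if and only if $I$ divides $m$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\chi(\sO_X)=c_1c_2/24=0$ and $h^3(X,\sO_X)=0$, so $q(X)=1+h^2(X,\sO_X)\geq 1$. By Yau's theorem $X$ has a Ricci-flat K\"ahler metric, and by the Bochner principle holomorphic vector fields and holomorphic $1$-forms are parallel. Hence the contraction pairing between $H^0(X,T_X)$ and $H^0(X,\Omega^1_X)$ is perfect. This means that the homomorphism $A\to\Alb(X)$ has bijective differential. It is therefore an isogeny, and we let $G$ be its kernel.

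The Albanese map is $A$-equivariant, so it is smooth and surjective. Its Stein factorization yields an \'etale cover of $\Alb(X)$, which is trivial by the universal property. Thus the fibre $F$ over the origin is connected. It is stable under $G$, and $K_F=K_X|_F$. The map $F\times A\to X$, $(y,a)\mapsto(-a)\cdot y$, is the quotient by the action $g(y,a)=(gy,a+g)$. This gives the presentation of $X$ and (i). As $I>1$, the fibre $F$ is not a point. Finally, (ii) and (iii) follow from $\dim A=q(X)$ and the equalities
\[
H^0(X,\Omega^1_X)=H^0(F,\Omega^1_F)^G\oplus H^0(A,\Omega^1_A),\qquad H^0(X,mK_X)=H^0(F,mK_F)^G.\qedhere
\]
\end{proof}

\subsection{Invariant Brauer classes on surfaces}
Let $S$ be a smooth projective surface with $H_1(S,\Z)=0$, and put
\[
M(S):=H^2(S,\Z)/\NS(S).
\]
This is a free abelian group. Since $H^3(S,\Z)=0$, the Kummer sequence gives an exact sequence
\begin{equation}\label{eq:brauer}
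0\longrightarrow M(S)\longrightarrow M(S)\otimes\Q\longrightarrow\Br(S)\longrightarrow 0 .
\end{equation}

\begin{lemma}\label{lem:brauer}
Let $\sigma$ be an automorphism of $S$ of finite order with $H^0(S,K_S)^\sigma=0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a natural isomorphism of finite groups $\Br(S)^\sigma\simeq M(S)_\sigma$.
\item Suppose that $S$ is a K3 surface of Picard number $\rho$, and that $\sigma$ acts on $H^0(S,K_S)$ by a root of unity whose order $I$ is a power of a prime $p$. Then
\[
M(S)_\sigma\simeq(\Z/p\Z)^r,\qquad r=\frac{22-\rho}{\varphi(I)}\geq 1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
An invariant class in $H^2(S,\Q)$ has no $(2,0)$-component, so it lies in $\NS(S)\otimes\Q$. Hence $1-\sigma^*$ is bijective on $M(S)\otimes\Q$, and (i) follows from the snake lemma applied to \eqref{eq:brauer}.

In case (ii), the operator $\Phi_I(\sigma^*)$ kills $H^{2,0}(S)$ and $H^{0,2}(S)$, so it maps $H^2(S,\Z)$ into $\NS(S)$. Thus $M(S)$ is a torsion free, hence projective, module of rank $r$ over the ring $\Z[\zeta_I]$. We conclude because $\Z[\zeta_I]/(1-\zeta_I)=\Z/\Phi_I(1)\Z=\Z/p\Z$.
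\end{proof}

\section{Threefolds whose index is not a prime power}\label{sec:positive}

In this section $X=(F\times A)/G$ is as in Proposition \ref{prop:structure}, and we assume that the order $I$ of $K_X$ is not a prime power. Fix a prime $p$ dividing $I$. Since $G$ is abelian, we can write $G=P\times H$, where $P$ is a $p$-group and $H$ has order prime to $p$. The goal is the following statement.

\begin{prop}\label{prop:uniruled}
The quotient $F/H$ is uniruled.
\end{prop}

We first explain how the positive half of Theorem \ref{thm:A} follows from it.

\begin{proof}[Proof of Theorem \ref{thm:A}(a)]
By Lemma \ref{lem:kill}, it is enough to show that $Z^4(X)$ has no $p$-torsion when $p$ divides $I$. Proposition \ref{prop:structure}(i) provides a finite surjective morphism $(F/H)\times A\to X/H$. So $X/H$ is uniruled, and its resolutions have no defect by Theorem \ref{thm:VT}. By Lemma \ref{lem:transfer}(ii), $Z^4(X)$ is killed by $|H|$, which is prime to $p$.
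\end{proof}

The rest of the section is devoted to Proposition \ref{prop:uniruled}. If $F$ is a curve, it has genus $1$ and $G$ acts on $H^0(F,K_F)$ through a character of order $I$. As $I$ is not a power of $p$, this character is nontrivial on $H$, and so $F/H\simeq\PP^1$.

From now on $F$ is a surface. We assume that $F/H$ is not uniruled, and derive a contradiction. Let $\mu\colon F'\to F/H$ be the minimal resolution. The action of $P$ on $F/H$ lifts to $F'$.

\begin{lemma}\label{lem:quotient}
The canonical bundle of $F'$ has finite order $m$, and $H^0(F',\Omega^1_{F'})^P=0$. If $p^a$ is the order of the character by which $P$ acts on the line $H^0(F',mK_{F'})$, then $I$ divides $mp^a$.
\end{lemma}

\begin{proof}
By the ramification formula, $K_F$ is the pullback of $K_{F/H}+\Delta$ for an effective $\Q$-divisor $\Delta$. Since $\mu$ is minimal, $K_{F'}=\mu^*K_{F/H}-D$ for an effective $\Q$-divisor $D$. Therefore $K_{F'}$ is numerically equivalent to $-(\mu^*\Delta+D)$. On the other hand $F'$ is not uniruled, so a positive multiple of $K_{F'}$ is effective. Intersecting with an ample class, we see that this multiple is trivial.

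Pullback along $F\dashrightarrow F'$ embeds the $P$-invariant $1$-forms and pluricanonical forms of $F'$ into the $G$-invariant ones of $F$. The remaining assertions now follow from parts (ii) and (iii) of Proposition \ref{prop:structure}.
\end{proof}

Since $I$ is not a power of $p$, the lemma shows that
\begin{equation}\label{eq:m}
m\text{ is not a power of }p,\text{ and in particular }m\neq1 .
\end{equation}
By the classification of surfaces, $F'$ is an Enriques surface or a bielliptic surface. We exclude the two cases separately.

\subsection{The Enriques case}
Here $m=2$, so $p$ is odd by \eqref{eq:m}. We claim that $P$ acts trivially on $H^0(F',2K_{F'})$. This is known (see \cite{MuOh}), and it can be seen as follows.

Let $T\to F'$ be the K3 cover, $\iota$ its involution, and $\omega$ a nonzero $2$-form on $T$, so that $\iota^*\omega=-\omega$. An element $g\in P$ has a lift $\tilde g\in\Aut(T)$ of odd order, which commutes with $\iota$. Write $\tilde g^*\omega=\zeta\omega$. The automorphism $\iota\tilde g$ has no fixed point, since $\iota$ is one of its powers. Its holomorphic Lefschetz number $1-\bar\zeta$ therefore vanishes. Hence $\zeta=1$, and the claim follows.

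Lemma \ref{lem:quotient} now says that $I$ divides $2$. This is impossible, because the odd prime $p$ divides $I$.

\subsection{The bielliptic case}
Here $\Pic^0(F')$ is an elliptic curve. It contains $K_{F'}$, which is the pullback of a torsion line bundle under the Albanese map. By Lemma \ref{lem:quotient} the group $P$ acts nontrivially on $H^0(F',\Omega^1_{F'})$, and hence on $\Pic^0(F')$. So some element of $P$ induces a group automorphism $\theta$ of $\Pic^0(F')$ of order $p$. The endomorphism ring of an elliptic curve has no zero divisors, so
\[
1+\theta+\dots+\theta^{p-1}=0 .
\]
We apply this relation to $K_{F'}$, which is fixed by $\theta$, and obtain $pK_{F'}\sim0$. This contradicts \eqref{eq:m}, and the proof of Proposition \ref{prop:uniruled} is complete. \qed

\section{The defect and the Brauer group of the fibre}\label{sec:defect}

In this section we prove Theorem \ref{thm:B}. There are two steps:
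\begin{enumerate}
\item we show that the defect is generated by classes coming from a fibre;
\item we construct cohomology classes with finite coefficients which detect these generators and vanish on all algebraic curves.
\end{enumerate}

\subsection{Generators of the defect}
With a view to Section \ref{sec:kod}, in this step we do not require the group to be cyclic.

\begin{lemma}\label{lem:upper}
Let $S$ be a smooth projective surface with $H_1(S,\Z)=0$, and let $G$ be a finite subgroup of an elliptic curve $E$. Suppose that $G$ acts on $S$ with a fixed point, and that $H^0(S,K_S)^G=0$. Set $X=(S\times E)/G$, and let $i\colon S\to X$ be the inclusion of the fibre of $X\to E/G$ over the origin. Then
\begin{equation}\label{eq:H2}
H_2(X,\Z)\simeq H_2(S,\Z)_G\oplus\Z,
\end{equation}
every class in this group is a Hodge class, and $i_*$ induces a surjection $M(S)_G\to Z^4(X)$.
\end{lemma}

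\begin{proof}
The map $X\to E/G$ is a fibre bundle with fibre $S$, whose monodromy is given by the action of $G$. Since $H_1(S,\Z)=0$, the Serre spectral sequence gives an exact sequence
\[
0\longrightarrow H_2(S,\Z)_G\xrightarrow{\ i_*\ }H_2(X,\Z)\longrightarrow H_2(E/G,\Z)\longrightarrow0 .
\]
The fixed point defines an algebraic section of the bundle, and its class splits the sequence. Next, $H^0(X,\Omega^2_X)=H^0(S,K_S)^G=0$, so all classes in $H_2(X,\Z)=H^4(X,\Z)$ are Hodge classes. The last assertion holds because the class of the section and the classes in $i_*\NS(S)$ are algebraic.
\end{proof}

\subsection{Degeneration to a polygon}\label{sub:deg}
We will need the second step both in equal and in mixed characteristic, so we work with \'etale cohomology. Let $R$ be a complete discrete valuation ring with algebraically closed residue field $k$ and fraction field $K$ of characteristic zero. Fix an integer $n\geq2$ and an integer $N\geq1$ invertible in $R$. A class in $H^2(-,\mu_N)$ of a proper scheme over $k$ or $\overline K$ has a \emph{degree} in $\Z/N\Z$ on every integral curve, obtained by pulling it back to the normalization. We extend the degree linearly to $1$-cycles.

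Let $\cS\to\Spec R$ be a smooth projective family of connected surfaces such that $H^1(\cS_k,\mu_N)=0$. Let $\sigma$ be an $R$-automorphism of $\cS$ with $\sigma^n=1$ which fixes a section $s\in\cS(R)$. Smooth and proper base change give identifications
\begin{equation}\label{eq:bc}
H^2(\cS_k,\mu_N)=H^2(\cS,\mu_N)=H^2(\cS_{\overline K},\mu_N).
\end{equation}
Let $\tau\neq0$ be an element of the maximal ideal of $R$. Let $E$ be the Tate curve over $K$ with parameter $\tau^n$, so that $E(\overline K)=\overline K^*/\tau^{n\Z}$, and let $\epsilon\in E(K)$ be the class of $\tau$. This point has order $n$. We set
\[
X:=(\cS_{\overline K}\times E_{\overline K})/\langle\sigma\times t_\epsilon\rangle,
\]
and denote again by $i\colon\cS_{\overline K}\to X$ the inclusion of the fibre over the origin.

\begin{prop}\label{prop:deg}
Let $\beta$ be a $\sigma$-invariant class in the group \eqref{eq:bc} which has degree zero on every curve in $\cS_k$. Then there is a class $b\in H^2(X,\mu_N)$ with $i^*b=\beta$ which has degree zero on every curve in $X$.
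\end{prop}

\begin{proof}
\emph{The model.} The curve $E$ extends to a flat projective curve $\cE$ over $R$, the Tate curve with $n$ sides \cite[Chapter VII]{DR}. Its special fibre $\cE_k$ is obtained from $\PP^1\times\Z/n\Z$ by gluing $(\infty,j)$ to $(0,j+1)$. The translation $t_\epsilon$ extends to $\cE$, and on $\cE_k$ it is the rotation $(z,j)\mapsto(z,j+1)$. Thus $G:=\Z/n\Z$ acts freely both on the closed points and on the irreducible components of $\cE_k$. As $\cE$ is proper over $R$, the action is free on all of $\cE$.

Put $\cX:=(\cS\times_R\cE)/G$ and $\cB:=\cE/G$. These schemes are flat and projective over $R$, and $\cX_{\overline K}=X$. The quotient map $\pi\colon\cS\times_R\cE\to\cX$ is an \'etale $G$-torsor. The morphism $f\colon\cX\to\cB$ is smooth and proper, since its pullback to $\cE$ is the second projection $\pr_2$. It has a section induced by $s$.

\smallskip
\emph{The class.} We have $f_*\mu_N=\mu_N$ and $R^1f_*\mu_N=0$. Because $f$ has a section, the Leray spectral sequence gives a split exact sequence
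\begin{equation}\label{eq:leray}
0\longrightarrow H^2(\cB,\mu_N)\longrightarrow H^2(\cX,\mu_N)\longrightarrow H^0(\cB,R^2f_*\mu_N)\longrightarrow0 .
\end{equation}
The pullback of $R^2f_*\mu_N$ to the connected scheme $\cE$ is constant with value $H^2(\cS,\mu_N)$. So the last term of \eqref{eq:leray} is $H^2(\cS,\mu_N)^\sigma$. Let $b\in H^2(\cX,\mu_N)$ be the unique class which maps to $\beta$ and vanishes on the section. We use the same letter for its restriction to $X$, which satisfies $i^*b=\beta$.

There is a sequence like \eqref{eq:leray} for $\pr_2\colon\cS\times_R\cE\to\cE$. The classes $\pi^*b$ and $\pr_1^*\beta$ have the same image in its last term. Both vanish on the section $\{s\}\times\cE$, the latter because $H^2(\Spec R,\mu_N)=0$. Therefore
\begin{equation}\label{eq:pullback}
\pi^*b=\pr_1^*\beta .
\end{equation}

\smallskip
\emph{Curves in the special fibre.} Let $C\subset\cX_k$ be an integral curve, and let $C'\subset\cS_k\times\cE_k$ be an irreducible component of $\pi^{-1}(C)$. The image of $C'$ in $\cE_k$ is a closed point or an irreducible component, so its stabilizer in $G$ is trivial. Hence the stabilizer of $C'$ is trivial too, which means that $C'\to C$ is birational. By \eqref{eq:pullback}, the degree of $b$ on $C$ equals the degree of $\beta$ on the cycle $(\pr_1)_*C'$. This is zero by assumption.

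\smallskip
\emph{Curves in the generic fibre.} Let $C\subset X$ be an integral curve. After replacing $R$ by its integral closure in a finite extension of $K$, which does not change the special fibre, we may assume that $C$ is defined over $K$. Its closure in $\cX$ is a flat proper curve over $R$. The trace map of such a curve commutes with base change \cite[Expos\'e XVIII, \S1.1]{SGA4}. So the degree of $b$ on $C$ equals its degree on the $1$-cycle associated with the special fibre of the closure, and this is zero by the previous paragraph.
\end{proof}

\subsection{The very general elliptic curve}
We can now combine the two steps.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Lemmas \ref{lem:brauer}(i) and \ref{lem:upper} give the surjection $\Br(S)^\sigma\simeq M(S)_\sigma\to Z^4(X)$.

Suppose now that $(S,\sigma)$ comes from a pair $(S_0,\sigma_0)$ over a countable algebraically closed field $k\subset\CC$, and that $j(E)\notin k$. Take $R=k[[\tau]]$ and $\cS=S_0\times_kR$ in \S\ref{sub:deg}. A fixed point of $\sigma_0$ provides the section $s$. The pair $(E,\epsilon)$ defines a point of the irreducible modular curve $Y_1(n)_k$, and so does the Tate curve with parameter $\tau^n$ together with its point $\tau$. Both $j$-invariants are transcendental over $k$, so these points are $k$-embeddings of the function field of $Y_1(n)_k$ into $\CC$ and into $\overline K$. The latter two fields are algebraically closed and have the cardinality of the continuum. Hence there is a $k$-isomorphism $\overline K\simeq\CC$ which carries one pair to the other. It identifies the threefold of \S\ref{sub:deg} with $X$.

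Let $u\in H_2(S,\Z)$ be a class with nonzero image in the finite group $M(S)_\sigma$. Choose $N$ and a homomorphism $\beta\colon M(S)_\sigma\to\Z/N\Z$ with $\beta(u)\neq0$. We may regard $\beta$ as a $\sigma$-invariant element of
\[
H^2(S,\mu_N)=\Hom(H_2(S,\Z),\Z/N\Z)
\]
which vanishes on $\NS(S)$, and in particular on the curves of $S_0$. The class $b$ of Proposition \ref{prop:deg} vanishes on all algebraic classes in $H_2(X,\Z)$, while $b(i_*u)=\beta(u)\neq0$. So $i_*u$ is not algebraic, and $M(S)_\sigma\to Z^4(X)$ is injective.
\end{proof}

\begin{rmk}\label{rmk:norm}
The norm map tells us which part of the defect comes from torsion classes. Write $\Lambda=H^2(S,\Z)$ and $\Nm=\sum_{j=0}^{n-1}(\sigma^j)^*$. By \eqref{eq:H2}, the torsion subgroup of $H^4(X,\Z)$ is that of $\Lambda_\sigma$, namely $\Ker\Nm/(1-\sigma^*)\Lambda$. The quotient of $\Lambda_\sigma$ by its torsion is isomorphic to $\Nm(\Lambda)$. So for very general $E$ we have an exact sequence
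\[
\Ker\Nm/(1-\sigma^*)\Lambda\longrightarrow Z^4(X)\longrightarrow\Nm(\Lambda)/\Nm(\NS(S))\longrightarrow0,
\]
whose last term is the defect of the integral Hodge conjecture modulo torsion. If $\sigma$ acts trivially on $\NS(S)$, then $\Nm$ is $n$ times the orthogonal projection to $\NS(S)\otimes\Q$. Since $\Lambda$ is unimodular, the last term is then the discriminant group $\NS(S)^\vee/\NS(S)$.
\end{rmk}

\section{Threefolds whose index is a prime power}\label{sec:negative}

\subsection{K3 fibres}
An automorphism of order $I$ of a K3 surface is \emph{purely non-symplectic} if it acts on the holomorphic $2$-forms by a primitive $I$-th root of unity. For such an automorphism, the canonical bundle of the threefold in Theorem \ref{thm:B} has order $I$. Together with Lemma \ref{lem:brauer}, that theorem gives the following.

\begin{cor}\label{cor:K3}
Let $I>1$ be a power of a prime $p$. Let $\sigma$ be a purely non-symplectic automorphism of order $I$, with a fixed point, of a projective K3 surface $S$ of Picard number $\rho$. Let $\epsilon$ be a point of order $I$ on a very general elliptic curve $E$. Then $X=(S\times E)/\langle\sigma\times t_\epsilon\rangle$ has canonical bundle of order $I$, and
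\[
Z^4(X)\simeq(\Z/p\Z)^{(22-\rho)/\varphi(I)}\neq0 .
\]
\end{cor}

Such pairs $(S,\sigma)$ exist over number fields for every prime power $I$ with $\varphi(I)\leq20$. Table \ref{table:K3} lists the examples of Kond\=o \cite{Kon} and Oguiso \cite{Og}. For $n=25$ the equation defines a double plane branched along a smooth sextic, and in the other rows it is the Weierstrass equation of an elliptic K3 surface. In each row $\zeta$ is a primitive $n$-th root of unity, and $\sigma$ multiplies the $2$-form $dx\wedge dt/y$ by $\zeta^w$.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\centering
\begin{tabular}{cllc}
\hline
$n$ & $S$ & $\sigma(x,y,t)$ & $w$\\
\hline
$32$ & $y^2=x^3+t^2x+t^{11}$ & $(\zeta^{18}x,\zeta^{11}y,\zeta^2t)$ & $9$\\
$27$ & $y^2=x^3+t^{10}+t$ & $(\zeta^2x,\zeta^3y,\zeta^6t)$ & $5$\\
$25$ & $y^2=x^5+t^5x+1$ & $(\zeta^{20}x,y,\zeta t)$ & $21$\\
$7$ & $y^2=x^3+t^3x+t^8$ & $(\zeta^3x,\zeta y,\zeta^2t)$ & $4$\\
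$11$ & $y^2=x^3+t^5x+t^2$ & $(\zeta^5x,\zeta^2y,\zeta^2t)$ & $5$\\
$13$ & $y^2=x^3+t^5x+t$ & $(\zeta^5x,\zeta y,\zeta^2t)$ & $6$\\
$17$ & $y^2=x^3+t^7x+t^2$ & $(\zeta^7x,\zeta^2y,\zeta^2t)$ & $7$\\
$19$ & $y^2=x^3+t^7x+t$ & $(\zeta^7x,\zeta y,\zeta^2t)$ & $8$\\
\hline
\end{tabular}
\medskip
\caption{K3 surfaces with a purely non-symplectic automorphism of order $n$.}\label{table:K3}
\end{table}

Each $\sigma$ in the table has a fixed point, because its holomorphic Lefschetz number $1+\zeta^{-w}$ is nonzero. A prime power $I$ with $\varphi(I)\leq20$ divides one of the listed values of $n$, and then $\sigma^{n/I}$ is as required.

\begin{ex}
\begin{enumerate}[label=(\alph*)]
\item Take the last row of Table \ref{table:K3}. Since $18$ divides $22-\rho$, we have $\rho=4$, so $Z^4(X)\simeq\Z/19\Z$ for very general $E$. An automorphism of order $19$ acts trivially on a lattice of rank $4$, and there is no even unimodular lattice of signature $(1,3)$. By Remark \ref{rmk:norm}, the conjecture fails for $X$ even modulo torsion.
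\item Let $S$ be the K3 surface $y^2=x^3+t^{11}+1$, and let $\sigma$ multiply $t$ by $\zeta_{11}$. The automorphism $(\zeta_3x,-y,\zeta_{11}t)$ is purely non-symplectic of order $66$, so $\varphi(66)=20$ divides $22-\rho$. Hence $\NS(S)$ is the unimodular lattice spanned by a fibre and the zero section. For very general $E$ we get $Z^4(X)\simeq(\Z/11\Z)^2$, and by Remark \ref{rmk:norm} all its elements are represented by torsion classes.
\item For the covering involution of a double plane with $\rho=1$, and for very general $E$, we get a threefold with $2K_X\sim0$ and $Z^4(X)\simeq(\Z/2\Z)^{21}$.
\end{enumerate}
\end{ex}

\subsection{Examples over number fields}
It remains to replace the very general elliptic curve by one defined over $\overline\Q$. For this we apply Proposition \ref{prop:deg} in mixed characteristic.

\begin{proof}[Proof of Theorem \ref{thm:A}(b)]
By Theorem \ref{thm:index}(iii) we have $\varphi(I)\leq20$. So there are a number field $L\subset\CC$ and a K3 surface $S$ over $L$, with a purely non-symplectic automorphism $\sigma$ of order $I$ which fixes an $L$-point. By \cite{BZ}, after enlarging $L$, the surface $S$ has ordinary reduction at a set of places of density one. Choose such a place $v$, of residue characteristic $\ell\neq p$, at which $S$ has a smooth projective model to which $\sigma$ extends. Let $R$ be the completed strict henselization of the local ring at $v$, and let $\cS$ be the model over $R$. The fixed point extends to a fixed section. Since $\cS_k$ is ordinary, its Picard number is at most $20$ (see \cite[Chapter 18]{Hu}).

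There is an element $\tau_0\in\ell\Z_\ell$ whose Tate curve $E$ has $j$-invariant $1/\ell$. After a finite extension of $R$ we can write $\tau_0=\tau^I$ with $\tau\in R$. We are now in the situation of \S\ref{sub:deg}, with $n=I$ and $N=p$. Fix an isomorphism $\overline K\simeq\CC$ over $L$, and view $X$ as a complex threefold. Its canonical bundle has order $I$. It is defined over a number field, since $j(E)$ is rational and $\epsilon$ is a torsion point.

The space $H^2(\cS_k,\mu_p)$ has dimension $22$ over $\Z/p\Z$, and having degree zero on all curves imposes at most $20$ linear conditions. So the classes with this property form a nonzero $\sigma$-stable subspace. As the order of $\sigma$ is a power of $p$, this subspace contains an invariant class $\beta\neq0$. Let $b$ be the class given by Proposition \ref{prop:deg}, and choose $u\in H_2(S(\CC),\Z)$ with $\beta(u)\neq0$. Then $i_*u$ is a Hodge class by Lemma \ref{lem:upper}, and it is not algebraic since $b(i_*u)\neq0$. Thus $Z^4(X)\neq0$, and it is a $p$-group by Lemma \ref{lem:kill}.
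\end{proof}

\section{Threefolds of Kodaira dimension zero}\label{sec:kod}

We finish by deducing Theorem \ref{thm:C}. Let $X$ be a smooth projective threefold of Kodaira dimension zero, and write $I=I(X)$. In view of Theorem \ref{thm:VT} we may assume that $I>1$.

\begin{proof}[Proof of Theorem \ref{thm:C}(a) and (c)]
If $p$ divides the order of $Z^4(X)$, then it divides $I$ by Lemma \ref{lem:kill}. Theorem \ref{thm:index} gives $\varphi(I)\leq20$ in all cases, so $p\leq19$. Conversely, every prime $p\leq19$ occurs by Corollary \ref{cor:K3} and Table \ref{table:K3}. This proves (a).

Under the hypothesis of (c), Theorem \ref{thm:index} shows that $q(X)>0$ and that $X$ is birational to a smooth projective threefold whose canonical bundle has order $I$. We conclude by Theorem \ref{thm:A}(a) and the birational invariance of the defect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(b)]
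Suppose that $p\geq7$ divides the order of $Z^4(X)$. Then $p$ divides $I$, so by Theorem \ref{thm:index} we may assume that $K_X$ is torsion. By Theorem \ref{thm:A}(a), $I$ is a power of $p$. Since $\varphi(I)\leq20$, we have $I=p$.

Write $X=(F\times A)/G$ as in Proposition \ref{prop:structure}, and let $P$ be the Sylow $p$-subgroup of $G$. The order of $K_F$ divides $p$, and it is at most $6$ by the classification of surfaces. So $K_F$ is trivial, and some $g\in P$ acts on $H^0(F,K_F)$ by a primitive $p$-th root of unity. If $F$ were an elliptic curve or an abelian surface, then $g$ would act nontrivially on $H^1(F,\Q)$. This is impossible, as this space has dimension at most $4<p-1$. Hence $F$ is a K3 surface and $A$ is an elliptic curve.

The Euler characteristic of the fixed locus of $P$ in $F$ is congruent to $24$ modulo $p$, so $P$ has a fixed point. Thus Lemma \ref{lem:upper} applies to $X'=(F\times A)/P$. The cover $X'\to X$ has degree prime to $p$, and $Z^4(X)$ is killed by $p$. Using Lemma \ref{lem:transfer}(i) we obtain surjections
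\[
M(F)_g\longrightarrow M(F)_P\longrightarrow Z^4(X')\longrightarrow Z^4(X).
\]
By Lemma \ref{lem:brauer}(ii), the first group is a vector space over $\Z/p\Z$ of dimension at most $21/(p-1)$. This gives the required bound.

Conversely, let $p\geq7$ and $1\leq r\leq21/(p-1)$. That is, $r\leq3$ for $p=7$, $r\leq2$ for $p=11$, and $r=1$ for $p=13,17,19$. By the classification in \cite{AST}, in each of these cases there is a projective K3 surface of Picard number $22-r(p-1)$ with a non-symplectic automorphism of order $p$. Such an automorphism has a fixed point by the holomorphic Lefschetz formula. Corollary \ref{cor:K3} then gives a threefold with defect $(\Z/p\Z)^r$.
\end{proof}

\end{document}
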